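\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Qp}{\mathbb Q_p}\newcommand{\Cp}{\mathbb C_p}
\newcommand{\R}{\mathcal R}\newcommand{\X}{\mathfrak X}
\newcommand{\z}{\mathfrak z}\newcommand{\vv}{\mathfrak v}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\RG}{\mathrm R\Gamma}\newcommand{\Det}{\mathrm{Det}}
\newcommand{\bDet}{\mathbf{Det}}\newcommand{\beps}{\boldsymbol\varepsilon}
\newcommand{\eps}{\varepsilon}\newcommand{\hot}{\widehat\otimes}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cris}}
\newcommand{\cyc}{\mathrm{cyc}}\newcommand{\Bt}{\widetilde{\mathbf B}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ind}{Ind}
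\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}

\title{Epsilon isomorphisms for analytic Lubin--Tate $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every finite extension $L$ of $\Qp$ we construct $\eps$-isomorphisms for affinoid families of $L$-analytic Lubin--Tate $(\varphi,\Gamma)$-modules of arbitrary rank. They are characterized by their behaviour at the boundary of the character variety. We also prove that they specialize to the de Rham $\eps$-isomorphism at every de Rham module. This is the existence part of the Lubin--Tate analogue of Kato's local $\eps$-conjecture, posed by Mal\v ci\'c, Steingart, Venjakob and Witzelsperger.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Serre duality on rigid Stein spaces enters Lubin--Tate Iwasawa theory through the character varieties of \cite{ST}. The compatibilities of trace maps proved by Mal\v ci\'c \cite{Mal} serve the reciprocity laws of Schneider and Venjakob \cite{SV}. Behind those laws stands a Lubin--Tate version of Kato's local $\eps$-conjecture, formulated in \cite{MSVW} after the model of \cite{Kat,Nak1}. It predicts that Bloch--Kato exponentials and Deligne--Langlands local constants together vary analytically in families. In \cite{MSVW} it is proved for the Lubin--Tate deformations of rank one, and hence of trianguline, de Rham modules.

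We first construct the predicted isomorphisms in all ranks. Let $M$ be an $L$-analytic $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring $\R_A$ of an affinoid algebra $A$. As in the conjecture, we assume that $\det M=\R_A(\delta)\otimes_A\cL(M)$ for a character $\delta\colon L^\times\to A^\times$ and an invertible $A$-module $\cL(M)$, which we identify with the $\delta$-eigenspace of $\det M$. Let $\RG(M)$ be the analytic cohomology, let $\Det(M):=\det_A(\RG(M)[1])$, and let $\Omega$ be a Lubin--Tate period.

\begin{introthm}[Theorem \ref{exist}, Propositions \ref{formal} and \ref{dual}]\label{T1}
There are canonical isomorphisms $\eps(M)\colon\cL(M)\to\Det(M)$ with the following properties.
\begin{enumerate}[(i)]
\item They commute with base change in $A$.
\item They are multiplicative in short exact sequences.
\item Replacing $\Omega$ by $a\Omega$, for $a\in o_L^\times$, multiplies $\eps(M)$ by $\delta(a)^{-1}$.
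\item If $e$ generates $\cL(M)$ and $e^*$ is the dual generator for the Tate dual $M^*$, then Tate duality pairs $\eps(M)(e)$ and $\eps(M^*)(e^*)$ to $(-\Omega)^{-d}\delta(-1)$.
\end{enumerate}
\end{introthm}

The substitution in (iii) has the same effect as changing the generator $u$ of the Tate module, and with it the variable of the Robba ring, to $au$. Our second result is the interpolation property.

\begin{introthm}[Theorem \ref{interp}]\label{T2}
If $M$ comes from a de Rham $L$-analytic $(\varphi,\Gamma)$-module with coefficients in a finite extension of $L$, then $\eps(M)$ is the de Rham $\eps$-isomorphism $\eps^{\dR}(M)$ of Definition \ref{defdR}.
\end{introthm}

No condition is imposed on $p$, on $L$, on the weights or on the Weil--Deligne representation. For $L=\Qp$, earlier results cover rank one \cite{Kat}, crystalline representations \cite{BB,LVZ}, trianguline families \cite{Nak1} and, through the $p$-adic Langlands correspondence, rank two \cite{Nak2,RJ}. For general $L$, the perfectness of Iwasawa cohomology beyond the trianguline case was obtained recently by M.~Schneider and Steingart \cite{SS}. We do not use that result.

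The proof of Theorem \ref{T1} takes place on the character variety $\X$ of $\Gamma$. Near its boundary the cohomology of the twists of $M$ is a vector bundle, and a basis of $M$ gives approximate trivializations of its determinant on a sequence of annuli. The residue trace turns the failure of these to come from a global trivialization into a linear form on the bounded functions on $\X$. The inclusion $tM\subset M$ makes this form invariant under a translation, and so it vanishes. The structure of $M^{\Psi=0}$ that we use goes back to Cherbonnier--Colmez and \cite{KPX}, and to \cite{Col,SV,Ste1} in the Lubin--Tate case. The boundary condition is suggested by Deligne's formula for highly ramified twists \cite{Del}. The vanishing argument resembles Dwork's transfer principle and the use of difference equations for determinants of Mellin transforms in \cite{LS}.

For Theorem \ref{T2} we show that $\eps(M)/\eps^{\dR}(M)$ depends only on the Weil representation of $M$. For $L=\Qp$, the passage from $M$ to its $p$-adic differential equation was studied in \cite{IN}. Brauer induction, used as in \cite{Del}, leaves representations induced from a character of a finite extension $E/L$. We treat these by moving the character along the character variety of $E$.

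Three limitations should be stated. First, the conjecture also asserts that its axioms determine $\eps$. We do not prove this; our $\eps$ is singled out by the boundary condition instead. Second, we make no integrality claim. Third, the statements depend on conventions for signs, for the trace on $H^2$ and for the additive character. We specify ours, and we have not matched them sign by sign with those of \cite{MSVW}. In particular, (iv) is the duality axiom in our conventions.

\subsection*{Notation and conventions}
Let $\pi$ be a uniformizer of $L$ and $q$ the size of the residue field, with $|\pi|=q^{-1}$. Let $LT$ be the Lubin--Tate group of $\pi$, with coordinate $T$, logarithm $t$, character $\chi_L$ and Tate module generator $u=(u_n)$. Put $\Gamma=o_L^\times$ and $\Gamma_n=1+\pi^no_L$. We write $\sigma_a$ for the action of $a\in\Gamma$. Class field theory sends $\pi$ to a geometric Frobenius, and $\mu_\lambda$ is the unramified character $\pi\mapsto\lambda$. Characters of $\Gamma$ are extended to $L^\times$ by $\pi\mapsto1$.

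The field $K\subset\Cp$ is complete and contains $L^{ab}$, hence $\Omega$, and $A$ is $K$-affinoid. Put $\eta_a=\exp(a\Omega t)\in o_K[[T]]$ for $a\in o_L$. Sending the Dirac distribution at $a$ to $\eta_a$ identifies the algebra $D(o_L,K)$ of $L$-analytic distributions with the ring $\R^+$ of functions on the open unit disc \cite{ST}.

Intervals refer to the valuation $v(T)$. They have rational endpoints and lie in a sufficiently small $(0,r_0]$. We write $M^I$ for the sections of $M$ over $I$, and $M^r=M^{(0,r]}$. The left inverse of $\varphi\colon M^I\to M^{I/q}$ is $\Psi$, and
\[
M^{I/q^n}=\bigoplus\nolimits_{a\in o_L/\pi^n}\eta_a\varphi^n(M^I).
\]
All $(\varphi,\Gamma)$-modules are $L$-analytic. So for closed $I$, every $\gamma$ near $1$ acts on $M^I$ as $\exp(\log(\gamma)\nabla)$ with $\nabla$ bounded, and $D(\Gamma,K)$ acts on $M^I$.

\section{Review of analytic cohomology}

\subsection{The character variety}
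Let $\X$ be the variety over $K$ of $L$-analytic characters of $\Gamma$, so that $\cO(\X)=D(\Gamma,K)$. Let $\kappa$ be the universal character, $\tau_\xi$ the translation by $\xi$, and $\X_A=\X\times\operatorname{Sp}A$. We write $s$ for $\nabla$ viewed as a function on $\X$. For $n\gg0$ let $Z_n\in D(\Gamma_n,K)$ correspond to $T$ under $\Gamma_n\cong o_L$, $\gamma\mapsto-\pi^{-n}\log\gamma$. Then $Z_n$ is a finite \'etale homomorphism from $\X$ to the Lubin--Tate disc, and
\begin{equation}\label{weight}
Z_{n+1}=[\pi](Z_n),\qquad s=-\Omega\pi^{-n}\,t(Z_n).
\end{equation}

The group $\Gamma$ is the product of a finite group and a group which $\log$ identifies with a $\mathbb Z_p$-lattice in some $\pi^{-k}o_L$. So the identity component of $\X$ is the quotient of the Lubin--Tate disc by a finite subgroup. It is therefore the open unit disc of a one-dimensional formal group over $o_K$, with a coordinate $z$. The other components are translates of it, and we transport $z$ to them.

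For a small interval $J$ let $\X^J$ be the locus $v(Z_n)\in q^nJ$. It is independent of $n$ as long as $q^nJ\subset(0,r_0]$, and it meets each component in an annulus. For closed $J$ we give $\cO(\X_A^J)$ the maximum of the Gauss norms on the boundary circles. Each $\tau_\xi$ acts isometrically on it once $J$ is small.

Choose $\z\in\cO(\X)$ to be a constant multiple of $z$ on the identity component and $1$ elsewhere. We scale it so that
\begin{equation}\label{norm}
\nabla=\vv\z,\qquad \vv(1)=q^{-1}-1 .
\end{equation}

\subsection{Herr complexes}
The cohomology $\RG(M)=\mathrm{RHom}_{D(\Gamma,K)}(K,[M\xrightarrow{\varphi-1}M])$ is computed by the complex $C_\varphi(M)=[M\to M^2\to M]$ with differentials
\[
m\mapsto(\z m,(\varphi-1)m),\qquad (x,y)\mapsto(\varphi-1)x-\z y .
\]
Define $C_\Psi(M)$ in the same way. The map $C_\varphi(M)\to C_\Psi(M)$ given in degree one by $(x,y)\mapsto(x,-\Psi y)$ is a quasi-isomorphism. These complexes are perfect over $A$, in degrees $[0,2]$, and commute with base change. This is \cite[Remark 3.2.2, Theorem 3.3.12]{Ste1} with $Z_n$ in place of $\z$. Our complexes are direct summands of those up to homotopy, because $\z$ and $Z_n/\z$ are comaximal. Since $\Psi$ is locally nilpotent on $M/M^r$, we may also use $C_\Psi(M^r)$.

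For affinoids $\operatorname{Sp}B\subset\X_A$, the complexes $\RG(M_B(\kappa^{-1}))$ form a perfect complex $\mathbf C(M)$ on $\X_A$. Put $\bDet(M)=\det(\mathbf C(M)[1])$. Its fibre at the trivial character is $\Det(M)$.

Let $M^*=M^\vee\otimes\R\,dt$, where $\varphi(dt)=\frac\pi q dt$ and $\sigma_a(dt)=a\,dt$. For the pairing $\langle m,m^*\rangle=\Res(m^*(m))$, the adjoint of $\Psi$ is $\varphi$ and the adjoint of $\z$ is $\bar\z\colon\xi\mapsto\z(\xi^{-1})$. So $C_\Psi(M)$ pairs with the complex $C_\varphi(M^*)$ formed with $\bar\z$. In degree one the pairing is
\begin{equation}\label{cup}
\bigl((x,y),(x',y')\bigr)\mapsto\langle x,y'\rangle-\langle y,x'\rangle .
\end{equation}
This is Tate duality, which is perfect \cite[\S4]{MSVW}, and \eqref{cup} fixes our normalization of the trace.

\subsection{Modifications}
For $n\gg0$, $\varphi$ identifies the completed stalk of $M$ at $u_n$ with the one at $u_{n+1}$. Call the resulting $A[[t]]$-module $D^+(M)$. It carries $\nabla$, and there are maps $\iota_n\colon M^r\to D^+(M)$ with $\iota_{n+1}\varphi=\iota_n$ and $\iota_n(t)=\pi^{-n}t$.

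By a \emph{modification} we mean a sub-$(\varphi,\Gamma)$-module $M'\subset M$ containing some $t^kM$, where either $M'=tM$ or $A$ is a field. Then $Q=D^+(M)/D^+(M')$ is $A$-projective of some rank $j$, and $\det M'=t^j\det M$.

\begin{lemma}\label{tors}
There is an exact triangle $\RG(M')\to\RG(M)\to[Q\xrightarrow{\nabla}Q]$, with the last term in degrees $0,1$. On cochains of $C_\varphi(M)$ the second map is $m\mapsto\iota_n(m)$, $(x,y)\mapsto\iota_n(\vv x)$, for $n\gg0$.
\end{lemma}
\begin{proof}
By Kiehl's Theorem B, $M^r/M'^r=\prod_nQ_n$, where $Q_n$ is the sum of the stalks at the primitive $\pi^n$-torsion points. As $\varphi$ maps $Q_n$ to $Q_{n+1}$, the map $\varphi-1$ is surjective on $M/M'$ with kernel $\varinjlim Q_n$. We have $Q_n=\Ind_{\Gamma_n}^\Gamma Q$, so Shapiro's lemma gives $\mathrm{RHom}_{D(\Gamma,K)}(K,Q_n)=[Q\xrightarrow{Z_n}Q]$. For $n\gg0$, $Z_n$ acts on $Q$ as $\exp_{LT}(-\pi^n\nabla/\Omega)$, which is $\nabla$ times an automorphism. So restriction to the Lie algebra, followed by projection to $Q$, is a quasi-isomorphism. By \eqref{norm} this is the stated map.
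\end{proof}

Apply the lemma to the twists by $\kappa^{-1}$. The cone of $\mathbf C(M')\to\mathbf C(M)$ is $[Q\xrightarrow{\nabla-s}Q]$, and $\det(\nabla-s\mid Q)$ is not a zero divisor on $\X_A$. Hence
\begin{equation}\label{mu}
\mathrm{mod}:=\Omega^j\det(\nabla-s\mid Q)^{-1}\cdot\det(\mathrm{incl})\colon\ \bDet(M')\to\bDet(M)
\end{equation}
extends to an isomorphism on all of $\X_A$.

\section{Analytic cohomology near the boundary}

\subsection{The bundle $M^{\Psi=0}$}
Put $F^J(M)=(M^J)^{\Psi=0}$ and $\theta_n(m)=\eta_{-1}\varphi^n(m)$.

\begin{lemma}\label{basis}
Let $I$ be closed and let $m_1,\dots,m_d$ be a basis of $M^I$. For $n\gg0$, uniformly for subintervals of $I$, the action of $D(\Gamma,K)$ on $F^{I/q^n}(M)$ extends continuously to $\cO(\X_A^{I/q^n})$, and the $\theta_n(m_i)$ form a basis. Moreover, for $f_i\in\R_A^I$,
\[
\theta_n\Bigl(\sum f_im_i\Bigr)=\sum f_{i,n}(Z_n)\,\theta_n(m_i)\quad\text{with } f_{i,n}\to f_i \text{ in }\R_A^I .
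\]
\end{lemma}
\begin{proof}
Give $M^I$ the norm defined by the basis. For $\gamma=\exp(-\pi^na)$ we have $\gamma\theta_n(m)=\theta_n(\eta_aG_n(a)m)$, where
\[
G_n(a)=\exp\Bigl(\Omega t\Bigl(\frac{1-e^{-\pi^na}}{\pi^n}-a\Bigr)\Bigr)\exp(-\pi^na\nabla).
\]
As an operator-valued power series in $a\in o_L$, $G_n$ tends to $1$ in the Gauss norm. This is uniform for subintervals, since $t$ and $\nabla$ are uniformly bounded on them. Now integrate against the distribution corresponding to $T$. We get
\begin{equation}\label{Tn}
Z_n\theta_n(m)=\theta_n(T_nm),\qquad c_n:=\|T_n-T\|\,\|T^{-1}\|\to0 .
\end{equation}
If $c_n<1$, then $T_n$ is invertible and $\|T_n^k-T^k\|\le c_n\|T^k\|$ for all $k\in\mathbb Z$. So $f(T_n)$ is defined for $f\in\R_A^I$, and $\|f(T_n)-f\|\le c_n\|f\|$. Thus $(f_i)\mapsto\sum f_i(T_n)m_i$ is within $c_n$ of an isometric isomorphism $(\R_A^I)^d\to M^I$. It is therefore bijective, and the inverses converge. Finally, $F^{I/q^n}(M)$ and $\cO(\X_A^{I/q^n})$ are induced from $\Gamma_n$ to $\Gamma$, from $\theta_n(M^I)$ and from $\{f(Z_n):f\in\R_A^I\}$ respectively.
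\end{proof}

A vector bundle on a closed annulus over a complete field is free, and a basis over a Berkovich point of $\operatorname{Sp}A$ can be approximated by one over a neighbourhood. So $M^{[r_0/q,r_0]}$ is free locally on $\operatorname{Sp}A$. By the lemma, the $F^J(M)$ are the sections of a vector bundle $\mathcal F(M)$ of rank $d$ on $\X_A^{(0,r]}$, for small $r$. We fix such an $r$.

\subsection{Comparison with cohomology}
Write $x^0=(1-\varphi\Psi)x$. For $\operatorname{Sp}B\subset\X_A^J$, the element $\z$ acts on $F^J(M_B(\kappa^{-1}))$ by an equation of the graph of $\kappa$, so its cokernel is $\mathcal F(M)\otimes B$. Hence $(x,y)\mapsto x^0$, on $C_\Psi(M_B^r(\kappa^{-1}))$, defines a morphism $\beta\colon\mathbf C(M)\to\mathcal F(M)[-1]$ over $\X_A^{(0,r]}$. It is functorial in $M$.

\begin{lemma}\label{inv}
Let $I$ be closed. If $r'$ is small and $\operatorname{Sp}B\subset\X_A^{(0,r']}$, then $\z$ is invertible on $M_B^I(\kappa^{-1})$.
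\end{lemma}
\begin{proof}
Choose $n$ with $\|Z_n\|<1$ on $M^I$. On the twist, $Z_n$ acts as $Z_n-_{LT}Z_n(\kappa)$, which is $Z_n-Z_n(\kappa)$ times an automorphism. This is invertible once $|Z_n(\kappa)|>\|Z_n\|$ on $\operatorname{Sp}B$. Since $\z$ divides $Z_n$, the claim follows.
\end{proof}

\begin{proposition}\label{bdry}
The morphism $\beta$ is a quasi-isomorphism over $\X_A^{(0,r']}$ for small $r'$. In particular $\RG(M)$ has Euler characteristic $-d$.
\end{proposition}
\begin{proof}
Both complexes are perfect, so it suffices to treat a fibre $N=M_x(\xi^{-1})$. There is an exact sequence of complexes
\[
0\to[N^{qr}\xrightarrow{1-\varphi}N^r]\xrightarrow{(\varphi,\,\mathrm{id})}[N^r\xrightarrow{\Psi-1}N^r]\to F^{(0,r]}(N)\to0 .
\]
On the last term $\z$ is injective, with cokernel the fibre of $\mathcal F(M)$. So we must show that $\z$ is a quasi-isomorphism on the first term.

Resolve $N^{qr}$ by the \v Cech complex of the intervals $[r/q^i,r/q^{i-1}]$ with $i\ge0$, and $N^r$ by that of the same intervals with $i\geq1$. In each \v Cech degree, $1-\varphi$ maps $\prod_{i\ge0}$ onto $\prod_{i\ge1}$, and its kernel projects isomorphically to the factor $i=0$. The first term is thus quasi-isomorphic to $[N^{[r,qr]}\to N^{[r,r]}]$. Now apply Lemma \ref{inv} to these two intervals. The last assertion follows because the Euler characteristic is locally constant on $\X_A$.
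\end{proof}

For modules defined over $L$, the Euler characteristic formula is due to Steingart; see the introduction of \cite{SS}.

\subsection{Approximate trivializations}
\begin{definition}
A basis $m=(m_i)$ of $M^I$ is \emph{special} if $e=m_1\wedge\dots\wedge m_d$ lies in $\cL(M)$. For $n\gg0$ it defines, through $\beta$, an isomorphism over $\X_A^{I/q^n}$:
\[
b_n(m)\colon\cL(M)\otimes\cO\to\bDet(M),\qquad e\mapsto\delta(\pi)^{-n}\,\theta_n(m_1)\wedge\dots\wedge\theta_n(m_d).
\]
\end{definition}
Special bases exist locally on $\operatorname{Sp}A$. We write $o(1)$ for a sequence of functions on the $\X_A^{I/q^n}$ whose norms tend to $0$.

\begin{lemma}\label{bn}
Let $m$ be a special basis of $M^I$.
\begin{enumerate}[(i)]
\item For any other special basis $m'$ we have $b_n(m')/b_n(m)=1+o(1)$.
\item $b_n(\varphi m)=b_{n+1}(m)$.
\item For $\xi\in\X(K)$, the identification $\bDet(M(\xi^{-1}))=\tau_\xi^*\bDet(M)$ respects the $b_n(m)$.
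\item If $M'\subset M$ is a modification, $t$ is invertible on $I$, and $m'$ is a special basis of $M'^I$, then $\mathrm{mod}(b_n(m')(t^je))=(1+o(1))\,b_n(m)(e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows by taking determinants in Lemma \ref{basis}. Parts (ii) and (iii) hold by definition. In (iv) we may take $m'=(t^jm_1,m_2,\dots,m_d)$. Frobenius acts on $t^je$ by $\pi^j\delta(\pi)$. So by Lemma \ref{basis} and \eqref{weight}, the inclusion sends $b_n(m')(t^je)$ to
\[
\pi^{-nj}t(Z_n)^j(1+o(1))\,b_n(m)(e)=(-s/\Omega)^j(1+o(1))\,b_n(m)(e).
\]
Also $s^{-1}=o(1)$ by \eqref{weight}, so $\det(\nabla-s\mid Q)=(-s)^j(1+o(1))$.
\end{proof}

\section{The theorem on the existence of $\eps$-isomorphisms}

\begin{theorem}\label{exist}
There is a unique isomorphism $\beps(M)\colon\cL(M)\otimes\cO_{\X_A}\to\bDet(M)$ such that
\begin{equation}\label{asym}
\beps(M)/b_n(m)=1+o(1)
\end{equation}
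for every special basis $m$, over any closed interval and any affinoid $A$-algebra.
\end{theorem}

We define $\eps(M)$ as the fibre of $\beps(M)$ at the trivial character.

\subsection{Reducing the proof of Theorem \ref{exist} to the vanishing of a residue}
A function on $\X_A$ vanishes if its norms tend to $0$ along circles approaching the boundary. This gives uniqueness, and so existence is local on $\operatorname{Sp}A$. Assume then that $\operatorname{Sp}A$ is connected and that $m$ is a special basis over $I=[r_0/q,r_0]$. We choose $r_0$ so that $t$ has no zero of valuation $r_0$. It suffices to achieve \eqref{asym} for $b_n=b_n(m)$. Indeed, \eqref{asym} can be checked on circles, and there Lemma \ref{bn}(i),(ii) compares any special basis with $m$.

Let $S_n=\X_A^{[r_0/q^n,r_0/q^n]}$, and let $D_n$ be the union of the closed discs which it bounds. Thus $b_n$ is defined between $S_n$ and $S_{n+1}$. Put $\mathcal E=\cL(M)^{-1}\otimes\bDet(M)$.

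\begin{lemma}\label{obstr}
The line bundle $\mathcal E$ has a generator $g_n$ on $D_n$. For bounded $f\in\cO(\X)$ the limit
\[
\ell_M(f)=\lim_n\Res_{S_n}\bigl(f\dlog(b_n/g_n)\bigr)\in A
\]
exists and depends neither on the $g_n$ nor on $m$. On each component of $\X$ it has the form $\Res(f\omega)$ with $\omega\in z^{-1}A\langle z^{-1}\rangle dz$. If $\ell_M=0$, then $\beps(M)$ exists.
\end{lemma}
\begin{proof}
Changing $g_n$ adds a form which is holomorphic on $D_n$. Changing $b_n$ by $1+o(1)$ changes the residue by $o(1)$, since $z\,d/dz$ has norm at most $1$. This proves the independence.

Now work on one component, and fix a large $n$. Use $b_n$ to glue $\mathcal E|_{D_n}$ to the trivial bundle on the complementary disc of $\mathbb P^1_A$. By GAGA the result is a power of $\cO(1)$, as it is trivial along $\infty$. Hence on $S_n$
\begin{equation}\label{birk}
b_n=z^kh_ng_n ,
\end{equation}
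where $k\in\mathbb Z$, $g_n$ generates $\mathcal E$ on $D_n$, and $h_n$ is a unit on the complementary disc with $h_n(\infty)=1$. The same formula extends $g_n$ to a generator on $D_{n+1}$.

On $S_{n+1}$ we have $b_{n+1}/b_n=1+o(1)$ by Lemma \ref{bn}. Splitting its logarithm into non-negative and negative powers of $z$ gives $b_{n+1}/b_n=f_n^+f_n^-$. Here $\|f_n^\pm-1\|\le c_n$ for a sequence $c_n$ decreasing to $0$. Put $g_{n+1}=f_n^+g_n$ and $h_{n+1}=f_n^-h_n$, and continue. Then \eqref{birk} holds for all large $n$ with the same $k$. The $g_n$ converge to a generator $g$ on the open disc, with $\|g/g_n-1\|\le c_n$ on $D_{n+1}$. The $h_n$ converge to a unit $h$ of $A\langle z^{-1}\rangle$. So the limit exists, with $\omega=\dlog(z^kh)$.

If $\ell_M=0$, then $k=0$ and $h=1$. For fixed $N$, the norm of $h_N-1$ on $S_n$ tends to its norm on $|z|=1$, which is at most $c_N$. Also $\|h_n/h_N-1\|\le c_N$ on $S_n$ for $n\geq N$. Hence $h_n=1+o(1)$, and $\beps(M)=g$ satisfies \eqref{asym}.
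\end{proof}

\subsection{The difference equation}
\begin{proof}[Proof of Theorem \ref{exist}]
We must show that $\ell_M=0$. The form $\ell_M$ commutes with base change. Lemma \ref{bn}(iv) gives $\ell_{tM}=\ell_M$. As $tM\cong M(\mu_\pi\chi_L)$, Lemma \ref{bn}(iii) turns this into
\begin{equation}\label{diff}
\ell_{M(\mu_\pi)}(f\circ\tau_{\chi_L})=\ell_M(f).
\end{equation}
Consider the family $M(\mu_\lambda)$ over the annulus $|\pi|\le|\lambda|\le1$, and expand $\ell_{M(\mu_\lambda)}=\sum_{i\in\mathbb Z}\ell_i\lambda^i$. Applying \eqref{diff} over $|\lambda|=1$ gives $\pi^i\ell_i(f\circ\tau_{\chi_L})=\ell_i(f)$. Each $\ell_i$ is bounded, and translation is an isometric bijection of the space of bounded functions. Comparing operator norms gives $\ell_i=0$ for $i\ne0$. Thus $\ell_M=\ell_0$ is invariant under $\tau_{\chi_L}$.

Some power of $\chi_L$ is a point $y_0$ of infinite order of the identity component. Fix a component and $f\in o_K[[z]]$, and let $\oplus$ be the formal group law. Then $y\mapsto\ell_M(f(z\oplus y))$ is a power series with bounded coefficients in $A$. It is constant on the infinite set $\mathbb Zy_0$, which lies in a closed disc of radius less than $1$. So it is constant.

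Differentiating at $y=0$ gives $\ell_M(wf')=0$, where $w\,d/dz$ is the invariant derivation and $w\in o_K[[z]]^\times$. Hence $\ell_M(wz^i)=0$ for all $i\ge0$. These elements span a $z$-adically dense submodule of $o_K[[z]]$. The form $\ell_M$ is $z$-adically continuous there, because the coefficients of $\omega$ tend to $0$. So $\ell_M=0$.
\end{proof}

\subsection{Some consequences}
\begin{proposition}\label{formal}
Theorem \ref{T1}(i)--(iii) hold. Moreover, the fibre of $\beps(M)$ at $\xi\in\X(K)$ is $\eps(M(\xi^{-1}))$.
\end{proposition}
\begin{proof}
Everything follows from the uniqueness in Theorem \ref{exist}. Base change is part of \eqref{asym}, and the last claim uses Lemma \ref{bn}(iii). Given $0\to M'\to M\to M''\to0$, join a special basis $m'$ of $M'$ with a lift of a special basis $m''$ of $M''$. The result $m$ is special, and $b_n(m)=b_n(m')\otimes b_n(m'')$ since $\beta$ is functorial. Finally, replacing $\Omega$ by $a\Omega$ replaces $\theta_n$ by $\sigma_a\theta_n\sigma_a^{-1}$. It therefore replaces $b_n(m)$ by $\kappa(a)^d\delta(a)^{-1}b_n(\sigma_a^{-1}m)$.
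\end{proof}

\begin{proposition}\label{dual}
Theorem \ref{T1}(iv) holds, with $e^*=e^\vee\otimes dt^{\otimes d}$.
\end{proposition}
\begin{proof}
Pair $\beps(M)(e)$ at $\xi$ with $\beps(M^*)(e^*)$ at $\xi^{-1}$. This gives a function on the identity component of $\X_A$. It suffices to show that it tends to $(-\Omega)^{-d}\delta(-1)$ along circles approaching the boundary. Take a special basis $m$ over $I$ with wedge $e$, and an interior point $r_1$ of $I$. For $n\gg0$ let $\operatorname{Sp}B$ be the circle $v(Z_n)=r_1$ in the identity component. Put $N=M_B(\kappa^{-1})$ and $J=I/q^n$.

\emph{Step 1.} We claim that the classes in $H^1(N)$ and $H^1(N^*)$ which correspond under $\beta$ to $a\in F^J(N)$ and $a'\in F^J(N^*)$ pair to
\begin{equation}\label{outin}
\langle\z^{-1}a,a'\rangle_{\mathrm{out}}-\langle\z^{-1}a,a'\rangle_{\mathrm{in}} ,
\end{equation}
where the residues are taken on the two boundary circles of $J$. This expression depends only on $a$ and $a'$ modulo $\z$.

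Take $\Psi$-cocycles over $(0,r]$, say $(\Psi-1)x=\z y$ and $(\Psi-1)x'=\bar\z y''$. The second lifts to the $\varphi$-cocycle $(x',-\varphi y''-\bar\z^{-1}x'^0)$, where the inverse is taken near the boundary. So \eqref{cup} equals
\[
-\langle\Psi x,y''\rangle-\langle y,x'\rangle-\langle\z^{-1}x^0,x'^0\rangle_{\mathrm{out}} .
\]
By Lemma \ref{inv} we can write $x=\z w$ on $[r/q,r]$, and then $y=(\Psi-1)w$ on the circle $r$. Hence
\[
\langle\Psi x,y''\rangle+\langle y,x'\rangle=\langle\Psi w,\Psi x'\rangle-\langle w,x'\rangle=-\langle w^0,x'^0\rangle=-\langle\z^{-1}x^0,x'^0\rangle_{\mathrm{in}} .
\]
In the last step we moved the circle $r/q$ to the inner boundary of $J$. This is allowed because $\z$ is invertible on $\mathcal F(N)$ in between. Since $\bar\z/\z$ has value $-1$ at the trivial character, $\beta$ sends the second class to $-x'^0$. The claim follows.

\emph{Step 2.} Let $m^*$ be the basis of $(M^*)^I$ with $m_k^*(m_i)=\delta_{ik}\,dt$. Take $a=\theta_n(m_i)$ and $a'=\eta_1\varphi^n(m_k^*)=\sigma_{-1}\theta_n(\sigma_{-1}m_k^*)$. Then $a'\equiv\theta_n(\sigma_{-1}m_k^*)$ modulo $\z$. Only the component of $\z^{-1}a$ in $\theta_n(N)$ pairs non-trivially with $a'$. This component is $\theta_n(g(T_n)m_i)$, where $g$ is $[\Gamma:\Gamma_n]^{-1}$ times the trace of $\xi\mapsto\z(\xi\kappa^{-1})^{-1}$ along $Z_n$.

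The function $g$ has a single simple pole, at $Z_n(\kappa)$. Residues commute with finite \'etale traces (compare \cite{Mal}). So by \eqref{weight} and \eqref{norm} the residue of $g\,dt$ is
\[
[\Gamma:\Gamma_n]^{-1}(-\pi^n/\Omega)\,\vv(1)=(\pi/q)^n\Omega^{-1}.
\]
The holomorphic part of $g$ does not contribute to \eqref{outin}. By \eqref{Tn}, the difference of $(T_n-Z_n(\kappa))^{-1}$ and $(T-Z_n(\kappa))^{-1}$ tends to $0$ on the boundary circles of $I$. Thus \eqref{outin} equals $(\pi/q)^n\Omega^{-1}(\delta_{ik}+o(1))$.

Now take the determinant. The factor $(\pi/q)^{nd}$ cancels the normalizing factors of $b_n(m)$ and $b_n(\sigma_{-1}m^*)$. The wedge of $\sigma_{-1}m^*$ is $(-1)^d\delta(-1)e^*$. Together with \eqref{asym} this gives the required limit.
\end{proof}

\section{The theorem on de Rham modules}

From now on $K=\Cp$. A \emph{de Rham module} is the base change of a de Rham analytic module with coefficients in a finite extension of $L$. Its determinant is of character type \cite{FX}.

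\subsection{Review of the de Rham $\eps$-isomorphism}
We recall the construction of \cite[\S\S5--7]{MSVW}, which follows \cite{Nak1}. The space $D_{\dR}=D^+(M)[1/t]^{\nabla=0}$ has a basis $v_i$ with $D^+(M)=\bigoplus t^{h_i}K[[t]]v_i$. The $h_i$ are the \emph{weights}, and we put $h=\sum h_i$. Let $\mathrm{Fil}^0=D_{\dR}\cap D^+(M)$, $t_M=D_{\dR}/\mathrm{Fil}^0$ and $D_{\cris}(M)=M[1/t]^\Gamma$.

The map $\exp\colon t_M=H^0(t^{-k}M/M)\to H^1(M)$, for $k\gg0$, is the connecting homomorphism. We normalize the dual exponential as
\begin{equation}\label{expstar}
\exp^*\colon H^1(M)\to D^+(M)/\nabla D^+(M)=\mathrm{Fil}^0,\qquad(x,y)\mapsto-\iota_n(\vv x).
\end{equation}
In other words, it sends an extension of $\R$ by $M$ to $-\nabla$ of a lift of $1$.

For $k,n\gg0$ and $r=v(u_n)$, the complex $[M^r\xrightarrow{\varphi-1}M^{r/q}]$ is quasi-isomorphic to $[t^{-k}M^r\to t^{-k}M^{r/q}\oplus Q_n]$. Here $Q_n$ is as in the proof of Lemma \ref{tors}, for $M\subset t^{-k}M$. Taking $\Gamma$-invariants gives a morphism
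\[
C_f(M)=[D_{\cris}(M)\to D_{\cris}(M)\oplus t_M]\to\RG(M).
\]
We use the Bloch--Kato theory of \cite[\S5]{MSVW} in the following form. This morphism is bijective on $H^0$ and injective on $H^1$. The images in $H^1(M)$ and $H^1(M^*)$ are exact annihilators of each other. The transpose of $\exp$ for $M^*$ is $\exp^*$, under the suitably scaled duality $t_{M^*}^\vee=\mathrm{Fil}^0$. One obtains an exact triangle
\begin{equation}\label{BK}
C_f(M)\to\RG(M)\to C_f(M^*)^\vee[-2].
\end{equation}
Cancelling the copies of $D_{\cris}$ gives $\vartheta\colon\Det(M)\cong\det t_M\otimes\det\mathrm{Fil}^0=\det D_{\dR}$.

Call $M$ \emph{generic} if $1-\varphi$ is bijective on $D_{\cris}(M)$ and on $D_{\cris}(M^*)$. Then $H^0(M)=H^2(M)=0$, and $0\to t_M\to H^1(M)\to\mathrm{Fil}^0\to0$ is exact. We fix the signs in the cancellation, which depend only on dimensions, so that for generic $M$
\begin{equation}\label{theta}
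\vartheta=\frac{\det(1-\varphi\mid D_{\cris}(M))}{\det(1-\varphi\mid D_{\cris}(M^*))}\cdot\det(\exp)^{-1}\otimes\det(\exp^*).
\end{equation}

Let $W=W(M)$ be the Weil--Deligne representation of $M$. It is an exact functor of $M[1/t]$. Let $\psi$ be the character $a/\pi^n\mapsto\eta_a(u_n)$ of $L/o_L$, and let $\eps(W,\psi)$ be the local constant of \cite{Del} for the measure with $\mathrm{vol}(o_L)=1$. Put $\Gamma^*(i)=(i-1)!$ for $i>0$ and $\Gamma^*(i)=(-1)^i/(-i)!$ for $i\le0$. For $e\in\cL(M)$ put $\iota(e)=\iota_n(\varphi^ne)$.

\begin{definition}\label{defdR}
The isomorphism $\eps^{\dR}(M)\colon\cL(M)\to\Det(M)$ is defined by
\[
\vartheta\bigl(\eps^{\dR}(M)(e)\bigr)=\eps(W,\psi)^{-1}\prod_i\Gamma^*(h_i)\cdot(\Omega t)^{-h}\iota(e).
\]
We put $\nu(M)=\eps(M)/\eps^{\dR}(M)\in K^\times$.
\end{definition}

If $M$ is generic and all $h_i\le0$, the definition reads
\begin{equation}\label{gamma}
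\det(\exp^*)\bigl(\eps^{\dR}(M)(e)\bigr)=\gamma(W,\psi)^{-1}\prod_i\Gamma^*(h_i)\cdot(\Omega t)^{-h}\iota(e).
\end{equation}
Here $\gamma(W,\psi)=\eps(W,\psi)L(W^\vee|\cdot|)/L(W)$. It is multiplicative and depends only on the semisimplified Weil representation $W^{ss}$.

\begin{theorem}\label{interp}
We have $\nu(M)=1$ for every de Rham module $M$.
\end{theorem}

\subsection{Reducing the proof of Theorem \ref{interp} to Weil representations}
\begin{lemma}\label{unram}
There is $j\in\mathbb Z$ with $\nu(M(\mu_\lambda))=\nu(M)\lambda^j$ for all $\lambda\in\overline L{}^\times$.
\end{lemma}
\begin{proof}
The units on $\mathbb G_m$ are monomials, and $\eps(W\otimes\mu_\lambda,\psi)$ is a monomial in $\lambda$. By base change for $\eps$, it suffices to construct \eqref{BK} for the family $M(\mu_\lambda)$ over closed annuli in $\mathbb G_m$. The construction of $C_f\to\RG$ applies to this family and to its dual.

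Write $C'$ for the third term of \eqref{BK}. It consists of free modules in degrees $1,2$, while $C_f$ lies in degrees $0,1$. So $\Hom(C_f[1],C')=0$ and $\Hom(C_f,C')=\Hom(H^1C_f,H^1C')$. As $H^1C'$ lies in a free module, the composite $C_f\to C'$ vanishes, since it does on fibres. We obtain a unique map from the cone of $C_f\to\RG$ to $C'$. It is a quasi-isomorphism, since it is one on fibres.
\end{proof}

All but finitely many $M(\mu_\lambda)$ are generic. So in the next three proofs we may twist and assume that the modules are generic.

\begin{lemma}\label{modif}
The number $\nu(M)$ is invariant under modifications.
\end{lemma}
\begin{proof}
It suffices to compare $M$ with the module $M_1\supset M$ for which $D^+(M_1)=t^{-k}K[[t]]D_{\dR}$, with $k\gg0$. On $Q=D^+(M_1)/D^+(M)$ the operator $\nabla$ is semisimple with kernel $t_M$. The product of its non-zero eigenvalues is $G=\prod_i\Gamma^*(h_i)/\Gamma^*(-k)$. So $\det(\nabla-s\mid Q)=(-s)^{\dim t_M}(G+O(s))$.

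Near the trivial character, $\mathbf C(M)$ and $\mathbf C(M_1)$ are free modules in degree one. Let $d_s$ be the differential of the twisted Herr complex. For $x\in t_M$ choose a lift $\tilde x\in M_1$, and extend the cocycle $\exp(x)=d_0\tilde x$ to a cocycle $c$ of $\mathbf C(M)$. Then $c-d_s\tilde x=-s\,c_1$ for a cocycle $c_1$ of $\mathbf C(M_1)$. The map to $Q$ of Lemma \ref{tors} kills $c$ and sends $d_s\tilde x$ to $-sx$. So it sends $c_1$ to $-x$. By \eqref{expstar}, $\exp^*(c_1)\equiv x$ modulo $\mathrm{Fil}^0$ at $s=0$.

The inclusion sends the class of $c$ to that of $-s\,c_1$, and it commutes with $\exp^*$. By \eqref{mu} and \eqref{theta}, we get $\vartheta_{M_1}\circ\mathrm{mod}=\Omega^jG^{-1}\vartheta_M$ at $s=0$, where $j=\dim Q=h+kd$. By Definition \ref{defdR} this means that $\mathrm{mod}(\eps^{\dR}(M)(t^je))=\eps^{\dR}(M_1)(e)$. The same identity holds for $\eps$, by Lemma \ref{bn}(iv) and \eqref{asym}.
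\end{proof}

Let $D_L$ be Berger's equivalence from $L$-analytic Galois representations to \'etale analytic modules \cite[Theorem D]{Ber}. It is compatible with the usual invariants of $p$-adic Hodge theory \cite[Theorem A]{Por}.

\begin{lemma}\label{weil}
Write $W(M)^{ss}=\bigoplus V_i\otimes\mu_{\lambda_i}$, where the $V_i$ are irreducible representations of $G_L$ with finite image. Then $\nu(M)=\prod\nu(D_L(V_i)(\mu_{\lambda_i}))$.
\end{lemma}
\begin{proof}
Each factor depends only on $V_i\otimes\mu_{\lambda_i}$. By Lemma \ref{modif} we may assume that all weights are $0$. For such modules $\nu$ is multiplicative in exact sequences, by \eqref{gamma} and Proposition \ref{formal}. After enlarging the coefficients, the graded pieces of the slope filtration \cite{Ked} have the form $D_L(V)(\mu_\lambda)$. Here $V$ is Hodge--Tate of weight $0$ at every embedding, so inertia acts through a finite quotient by Sen's theorem. Its absolutely irreducible constituents are therefore unramified twists of representations with finite image.
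\end{proof}

\begin{lemma}\label{rankone}
If $M$ has rank one, then $\nu(M)=1$.
\end{lemma}
\begin{proof}
We may assume that $M=\R(\delta)$ with $\delta=\mu_\lambda\xi^{-1}$, where $\xi$ has finite order and $\lambda\notin\pi^{\mathbb Z}q^{\mathbb Z}$. Let $f\in\R^+$ solve $f-\lambda\varphi(f)=\eta_{-1}$. In $\R(\mu_\lambda)=\R e$ we have $\Psi(fe)=fe$. So $(fe,0)$ is a global section of $H^1\mathbf C(\R(\mu_\lambda))$. Its image under $\beta$ is $\eta_{-1}e$, which equals $b_n(e)(e)$ for all $n$.

A Laurent series whose Gauss norms tend to $0$ at the boundary is zero. Hence $\beps(\R(\mu_\lambda))(e)=(fe,0)$ near the boundary. By the identity theorem, this holds wherever $H^0$ and $H^2$ vanish. So $\eps(M)(e)$ is the class of $(fe,0)$.

The function $\vv$ vanishes at the non-trivial characters of finite order. On smooth representations it therefore acts as $\vv(1)$ times the average over $\Gamma$. Also
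\[
f([a]u_n)=\sum_{i=1}^{n}\lambda^{n-i}\psi(-a/\pi^i)+\frac{\lambda^n}{1-\lambda},\qquad\iota_n(e)=\lambda^{-n}\iota(e).
\]
By \eqref{expstar} and \eqref{norm}, $\exp^*(\eps(M)(e))$ is $\iota(e)$ times
\[
\int_{o_L^\times}\delta(a)\Bigl(\sum_{i=1}^n\lambda^{-i}\psi(-a/\pi^i)+\frac1{1-\lambda}\Bigr)da ,
\]
where $da$ is the additive measure. For $\xi=1$ this equals $(1-q^{-1}\lambda^{-1})/(1-\lambda)$. For $\xi$ of conductor $c>0$ it equals $q^{-c}\sum_{a\in(o_L/\pi^c)^\times}\delta(a/\pi^c)\psi(-a/\pi^c)$. In both cases it is $\gamma(\delta,\psi)^{-1}$, as \eqref{gamma} requires.
\end{proof}

The remaining ingredient is proved in the next section.

\begin{proposition}\label{ind}
Let $E/L$ be finite and let $\alpha_0$ be a character of $G_E$ of finite order. Then $\nu(D_L(\Ind_E^L\alpha_0)(\mu_\lambda))=\nu(D_L(\Ind_E^L1))$ for all $\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{interp}]
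By Lemma \ref{weil} we may assume that $M=D_L(V)(\mu_\lambda)$, where $V$ has finite image and dimension $d$. By \cite[Proposition 1.5]{Del}, the virtual representation $V-d\cdot1$ is an integral combination of elements $\Ind_E^L(\alpha_0-1)$. Proposition \ref{ind} gives $\nu(M)=\nu(\R(\mu_\lambda))^d$, which is $1$ by Lemma \ref{rankone}.
\end{proof}

\section{Changing the base field}

\subsection{Analytic families of Galois representations}
We need Berger's functor in families. The proof adapts the Taylor series method of \cite{Ber}. Let $\Bt^I\supset\R_L^I$ be the period ring of \cite[\S3]{Ber}, indexed by our intervals, and let $F\supset L$ be a finite Galois extension of $\Qp$.

\begin{lemma}\label{family}
Let $B$ be a reduced $F$-affinoid algebra. Let $V$ be a continuous representation of $G_L$ on a finite free $B$-module, all of whose fibres are $L$-analytic. There is an analytic $(\varphi,\Gamma)$-module $D_L(V)$ over $\R_B$ with equivariant isomorphisms
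\[
(\Bt^I\hot_LB)\otimes_{\R_B^I}D_L(V)^I=\Bt^I\hot_LV
\]
for small $I$. It is an exact tensor functor of $V$, and its fibres are Berger's modules. In rank one it is of character type.
\end{lemma}
\begin{proof}
Take $I=[v(u_{n+1}),v(u_n)]$ with $n\gg0$. Call a vector \emph{analytic} if its orbit map is a convergent power series in $\log\chi_L(g)$ on some open subgroup of $G_L$. By \cite[Theorem 4.4]{Ber}, the analytic vectors of $\Bt^I$ form the ring
\[
\mathcal A=\bigcup\nolimits_{L',m}\varphi^{-m}\bigl(\R(L')^{I/q^m}\bigr).
\]
Here $L'/L$ is finite, and $\R(L')$ is the finite \'etale extension of $\R_L$ attached to $L'L_\infty/L_\infty$. The same holds on the two boundary circles. The ring $\mathcal A$ is dense in $\Bt^I$, and its image in $\Bt^I/t=\Cp^2$ is $\overline L{}^2$. By Baire's theorem and the closed graph theorem, the vectors analytic on a fixed subgroup embed continuously in one term of the union. So the description persists after applying $\hot_LB$ to each term.

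We first construct an analytic basis of $\Bt^I\hot_LV$, locally on $B$. By \cite{BC}, this module is the base change of a free module $D$ coming from the cyclotomic $(\varphi,\Gamma)$-module of $V$. The base of $D$ is $C\hot_LB$, where $C\subset\Bt^I$ is the ring of the cyclotomic annulus of $L$, with scalars extended from the maximal unramified subfield of $L$ to $L$. Let $X$ be its coordinate.

The Lie algebra action gives a connection $\partial=d/dX$ on $D$, with simple poles at the zeros of $t_{\cyc}$. Its residues are, up to units, the Sen operators of $V$ at the embeddings of $L$. As $B$ is reduced, they vanish except at the identity embedding. Let $P\in C$ generate the ideal of the remaining zeros, so that $P\Bt^I=t\Bt^I$. Then $P^k\partial^k=\prod_{i<k}(P\partial-iP')$ preserves $D$, and its norm grows at most geometrically in $k$.

The image of $X$ in $\Bt^I/t$ is algebraic, so $X=X_0+tw$ with $X_0\in\mathcal A$. Approximating $w$ in $\mathcal A$ gives $X'\in\mathcal A$ with $(X'-X)/P$ arbitrarily small. For $m\in D$ put
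\[
m'=\sum_{k\ge0}(X'-X)^k\,\partial^km/k!\ \in\Bt^I\hot_LV .
\]
This is close to $m$, so a basis of $D$ gives a basis of $\Bt^I\hot_LV$. An element $g$ near $1$ acts on $D[1/P]$ by $\sum(gX-X)^k\partial^k/k!$. The binomial theorem then gives
\[
g(m')=\sum_{k\ge0}(gX'-X)^k\,\partial^km/k! .
\]
Now $gX'-X'$ is a power series in $\log\chi_L(g)$ without constant term, with coefficients in the closed ideal $(P)$. So $m'$ is analytic.

It follows that the analytic vectors of $\Bt^I\hot_LV$ are free on this basis over those of $\Bt^I\hot_LB$; see \cite[\S2]{Ber}. The same holds on the boundary circles. Hence the matrices of $G_L$, and of $\varphi$ between the two circles, are defined at some level $(L',m)$. Apply $\varphi^m$, descend along $\R(L')/\R_L$, and glue the translates under Frobenius. This produces $D_L(V)$.

Any two choices agree at a higher level. So the construction is canonical, glues over $B$, and respects tensor products and base change. It is exact because $D$ is exact in $V$ and $m\mapsto m'$ is functorial. Over a field it is Berger's construction. In rank one, an unramified period times a basis of $V$ is an analytic eigenvector for $\varphi$ and $\Gamma$.
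\end{proof}

\subsection{Comparing periods}
We make the choices of the introduction for $E$ as well, and mark them by a subscript. We view $t_L$ and $t_E$ in $\mathbf B_{\dR}^+$.

\begin{lemma}\label{period}
Define $b\in E^\times$ by $\psi_E(x)=\psi_L(\Tr_{E/L}(bx))$. Then $\Omega_Et_E=b\,\Omega_Lt_L$ in $\mathrm{gr}^1\mathbf B_{\dR}$. Moreover, $\log\chi_L$ and $\log\chi_E$ have the same class in $H^1(G_E,\mathbf B_{\dR}^+)$.
\end{lemma}
\begin{proof}
Fix a generator $\zeta$ of $\mathbb Z_p(1)$, with associated character $\psi_\zeta$ of $\Qp/\mathbb Z_p$. Write $\psi_L(x)=\psi_\zeta(\Tr_{L/\Qp}(b_Lx))$. Then $b=b_E/b_L$, so it suffices to show that $\Omega_Lt_L=b_L\log[\zeta]$ in $\mathrm{gr}^1$.

The homomorphism $\eta_1\colon LT\to\widehat{\mathbb G}_m$ over $o_{\Cp}$ sends $au$ to $\Tr_{L/\Qp}(ab_L)\zeta$. Let $u_{\mathrm{id}}$ be the projection of $u$ to the summand of $T_pLT\otimes_{\mathbb Z_p}\Cp$ on which $L$ acts through its inclusion in $\Cp$. Then $u_{\mathrm{id}}$ maps to $b_L\zeta$. This summand is the subspace $\mathrm{Lie}(LT)\otimes\Cp(1)$ of the Hodge--Tate sequence, which is functorial over $o_{\Cp}$. So $\eta_1$ acts on it by its derivative $\Omega_L$. By Fontaine's description of the Hodge--Tate decomposition \cite{Fon}, the coordinates of $u_{\mathrm{id}}$ and $\zeta$ in the standard bases of the Lie algebras are $t_L$ and $\log[\zeta]$. This proves the first claim.

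For the second, $g(\Omega_L)=\chi_{\cyc}(g)\chi_L(g)^{-1}\Omega_L$, and likewise for $E$. So both classes equal $\log\chi_{\cyc}$ in $H^1(G_E,\Cp)=H^1(G_E,\mathbf B_{\dR}^+)$.
\end{proof}

\subsection{Proof of Proposition \ref{ind}}
By Lemma \ref{unram} it suffices to prove the following. Let $\xi_0$ be a character of $o_E^\times$ of finite order. Then, for all but finitely many units $\lambda_0$,
\begin{equation}\label{goal}
\nu(D_L(\Ind\mu_{\lambda_0}\xi_0))=\nu(D_L(\Ind1)).
\end{equation}
We exclude $\lambda_0=\chi_{\cyc}(\pi_E)$ and the units in $\pi_E^{\mathbb Z}\cup q_E^{-1}\pi_E^{\mathbb Z}$.

Enlarge $F$ to contain $E$, $\lambda_0$ and the values of $\xi_0$. In the $E$-analytic character variety of $o_E^\times$ over $F$, choose an affinoid $\operatorname{Sp}B$ which becomes a closed disc over $\Cp$. We take it to contain $\xi_0$ and the $\chi_E^k$ for all $k$ in some congruence class. This is possible because the powers of $\chi_E$ meet every component and have compact closure. Put
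\[
\alpha=\mu_{\lambda_0}\kappa\colon G_E\to B^\times,\qquad V=\Ind_E^L\alpha .
\]
Let $M_E$ and $M_L$ be the base changes of $D_E(\alpha)$ and $D_L(V)$ to $B\hot_F\Cp$.

\emph{Step 1: a class common to both theories.} By the choice of $\lambda_0$, no fibre of $\alpha$ is trivial or cyclotomic. So $H=H^1(G_E,\alpha)$ is projective over $B$ of rank $[E:\Qp]$ and commutes with base change. For an embedding $\sigma\ne\mathrm{id}$ of $E$, the Sen operator of $\alpha$ at $\sigma$ is zero. The Sen operator of an extension therefore defines a $B$-linear map $H\to(\Cp\hot_{E,\sigma}\alpha)^{G_E}$. The target is an invertible module, by Sen theory in families \cite{BC}.

As $B$ is Dedekind, the common kernel of these $[E:\Qp]-1$ maps is a non-zero direct summand of $H$. Choose $c$ in it with $c(\xi_0)\ne0$. The extension $c$ has $E$-analytic fibres. The extension of $B$ by $V$ given by Shapiro's lemma has $L$-analytic fibres, because over $G_F$ its class is the sum of the conjugates of $c$. Lemma \ref{family} gives classes $c_E\in H^1(M_E)$ and $c_L\in H^1(M_L)$.

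\emph{Step 2: comparison at de Rham points.} Call $x\in\operatorname{Sp}B$ \emph{good} if $c(x)\ne0$ and $x$ is $\chi_E^k$ times a character of finite order, with $k\le0$. Good points are Zariski dense, and $\xi_0$ is good. At a good point both modules are de Rham and generic. The weight of $M_E$ is $k$, and the weights of $M_L$ are $k,0,\dots,0$. Also $c_E(x)\ne0$: a splitting over $\Cp$ would descend along a continuous linear projection to the residue field of $x$.

Over $G_F$ we have $V=\alpha\oplus V'$, where $V'$ is the sum of the other conjugates of $\alpha$. Put $S'=V'\hot_F\Cp$. By Lemma \ref{family},
\[
D^+(M_L)/t=V\hot_F\Cp=D^+(M_E)/t\ \oplus\ S' .
\]
Taking determinants and using $\iota$ gives
\begin{equation}\label{lines}
\cL(M_L)\cong\cL(M_E)\otimes\det S'.
\end{equation}

At a good point, $D_{\dR}(M_L)=\Cp\otimes_F(\mathbf B_{\dR}\otimes_FV)^{G_F}$, after enlarging $F$ to contain the residue field. This splits accordingly as $D_{\dR}(M_E)\oplus S'$. In particular the projection $D^+(M_L)/t\to S'$ kills the image of $\nabla$ at good points, hence everywhere. So formula \eqref{expstar} defines a map $\mathrm{pr}\colon H^1(M_L)\to S'$ over $B\hot_F\Cp$. At good points it is the $S'$-component of $\exp^*$.

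We claim that at good points
\begin{equation}\label{expc}
\exp^*(c_L)=(\exp^*(c_E),0).
\end{equation}
By \eqref{expstar}, the image of $c_L$ in $H^1(G_F,\mathbf B_{\dR}\otimes_FV)$ is $-\exp^*(c_L)\cup\log\chi_L$, and this determines $\exp^*(c_L)$. The same holds for $E$. The $\alpha$-component of $c_L$ is $c$, so Lemma \ref{period} gives the first entry of \eqref{expc}. The other components of $c_L$ are conjugates of $c$. Their Sen operators at the identity embedding vanish, so they split over $\Cp$, and hence over $\mathbf B_{\dR}^+$. This proves the claim.

\emph{Step 3: a meromorphic function.} By \eqref{expc}, $\mathrm{pr}(c_L)=0$. On a Zariski open set containing the good points, $H^0$ and $H^2$ of both modules vanish, $c_E$ generates $H^1(M_E)$, and
\[
0\to\cO\,c_L\to H^1(M_L)\xrightarrow{\mathrm{pr}}S'\to0
\]
is exact. Sending $c_L$ to $c_E$ gives $\Det(M_L)\cong\Det(M_E)\otimes\det S'$ there. Together with \eqref{lines}, this makes $\Phi=\eps(M_L)/\eps(M_E)$ a meromorphic function on the disc. It is regular and non-zero at the good points.

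Let $x$ be good, and let $W_x$ be the smooth character $a\mapsto\alpha_x(a)a^{-k}$ of $E^\times$. Then $W(M_{E,x})=W_x$ and $W(M_{L,x})=\Ind W_x$. By \eqref{expc}, our isomorphism of determinants is compatible with $\det(\exp^*)$. So \eqref{gamma} gives
\[
\frac{\eps^{\dR}(M_{L,x})}{\eps^{\dR}(M_{E,x})}=\frac{\gamma(W_x,\psi_E)}{\gamma(\Ind W_x,\psi_L)}\Bigl(\frac{\Omega_Et_E}{\Omega_Lt_L}\Bigr)^k=C_0\,W_x(b)\,b^k=C_0\,\alpha_x(b),
\]
with $C_0$ independent of $x$. Here we used Lemma \ref{period}, the inductivity of local constants in degree zero, and their dependence on the additive character \cite{Del}. By Lemma \ref{rankone} for $E$, $\nu(M_{E,x})=1$. So the meromorphic function $\Phi_1=\Phi/(C_0\,\alpha(b))$ satisfies
\[
\Phi_1(x)=\nu(M_{L,x})\quad\text{for every good }x.
\]

\emph{Step 4: constancy.} For $x=\chi_E^k$ we have $\Ind W_x=(\Ind1)\otimes\mu_{\lambda_k}$, where $\lambda_k^f=\lambda_0\pi_E^{-k}$ and $f$ is the residue degree of $E/L$. Lemmas \ref{weil} and \ref{unram} give an integer $j$ such that
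\[
\Phi_1(\chi_E^k)=\nu(D_L(\Ind1))\,\lambda_k^{\,j}
\]
whenever $\chi_E^k$ is good. Fix such a $k$, and choose good exponents $k_i\to-\infty$ with $\chi_E^{k_i}\to\chi_E^k$. Then $|\lambda_{k_i}|\to0$, while $\Phi_1(\chi_E^{k_i})\to\Phi_1(\chi_E^k)\ne0$. This forces $j=0$. So $\Phi_1$ takes the value $\nu(D_L(\Ind1))$ at infinitely many points of a closed disc, and it is therefore constant. Evaluating at $\xi_0$ gives \eqref{goal}. This completes the proofs of Proposition \ref{ind} and Theorem \ref{T2}. \qed

\end{document}
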